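\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}{Condition}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Hi}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\V}{\mathcal V}
\newcommand{\T}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fc}{\mathfrak c}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
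\newcommand{\pp}{\mathrm{pp}}
\newcommand{\thr}{\mathrm{th}}
\newcommand{\Ran}{\operatorname{Ran}}

\title{The massive Nelson model in a constant magnetic field:\\ completeness of scattering at all energies and couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a non-relativistic particle in three dimensions which moves in a constant magnetic field and is linearly coupled to a massive scalar field with an ultraviolet cutoff. We prove that the incoming and the outgoing asymptotic vacua both coincide with the singular spectral subspace of the fiber Hamiltonians. The wave operators built on this space, and the scattering operator, are therefore unitary. The magnetic field may be arbitrarily weak, and the coupling, the energy, the momentum and the number of bosons are unrestricted. The singular spectrum of each fiber lies in a closed set of Hausdorff dimension zero, and it is pure point if the mass shells are analytic. In place of a Mourre estimate we use a unique continuation property: a boson which is far from the particle but does not escape must travel with it.
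\end{abstract}

\tableofcontents

\section{Introduction}

Asymptotic completeness (AC) for a confined particle coupled to a massive Bose field has been known since the work of Derezi\'nski and G\'erard \cite{DG}. Much less is known when the particle, which we call the electron, can travel to infinity. Fr\"ohlich, Griesemer and Schlein \cite{FGS} treated massless bosons with an infrared cutoff, at weak coupling and for slow electrons. G\'erard, M{\o}ller and Rasmussen \cite{GMR} treated models truncated to at most one boson. Dybalski and M{\o}ller \cite{DM}, using the Mourre estimate of \cite{MR}, proved AC for the translation invariant massive Nelson model at any coupling, below the two-boson threshold. They left the higher energies as an open problem.

The difficulty above that threshold is rescattering. The electron may emit one boson, be deflected by a second, and catch the first again. In non-relativistic $N$-body theory, convexity of the kinetic energy prevents this from going on for ever. The dispersion relations of a strongly dressed electron, however, need not be convex or monotone. They may cross, lie in the continuum, or accumulate at thresholds.

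Here we exclude endless rescattering, at all energies and couplings, for the three-dimensional massive Nelson model in a constant magnetic field $B\ne0$. The model is invariant under all magnetic translations, and the electron travels freely along the field. It has the features that make the problem hard: mass renormalization, any number of asymptotic bosons, and bosons which are slower than the electron or move with it. We assume nothing about embedded eigenvalues or threshold resonances, and the form factor is any Schwartz function. We know of no published completeness theorem for this model. For the ground states of related models see \cite{AGG}, and for the $N$-body theory in a magnetic field see \cite{GL}.

The result falls short of a full solution of the problem in \cite{DM} in two respects. First, it does not cover $B=0$. Second, our space of dressed electrons is the singular spectral subspace of the fiber Hamiltonians, while \cite{DM} uses the pure point subspace. We show that a singular continuous part could only live on a set of dimension zero, and that it is absent if the mass shells are analytic. We do not prove that embedded shells are analytic.

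Let us describe the proof. By a standard argument, every state is built from asymptotic bosons and an asymptotic vacuum. The task is to identify the vacua. Conservation of the pseudomomentum keeps the electron near a field line \cite{AHS}, so a boson with non-zero transverse momentum eventually escapes. This does not settle the matter. The transverse momenta could tend to zero while the electron shuttles along the field between bosons of different velocities.

To rule this out, consider the bosons at a large distance $R$ from the field line, over times of order $R^2$. In suitable variables their amplitude solves the free Schr\"odinger equation in the transverse plane, with a source that is a point on this scale. In a vacuum nothing is radiated, so the source has frequencies of one sign only and is analytic in a half-plane of time. Now cut the source off to the region where the boson is at longitudinal distance at least $\eps R^2$ from the electron. By finite propagation speed the result vanishes on a time interval, and hence it vanishes identically. It follows that each distant boson has the mean longitudinal velocity of the electron.

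We then remove the bosons one length scale at a time. This shows that the energy of a vacuum is an eigenvalue or a threshold, where thresholds are defined recursively in terms of velocities. The same argument, applied to the tail of an eigenvector, proves rapid decay away from thresholds. Rapid decay makes the mass shells smooth, and smoothness makes the next thresholds a small set. This closes an induction on the energy.

Several ingredients are borrowed. The splitting into incoming and outgoing waves is that of Enss \cite{En}. That a non-radiating source has no frequencies in the continuous spectrum is used in \cite{KK}. The conflict between a one-sided spectrum and finite speed is the idea of Hegerfeldt's theorem \cite{He}. Decay of eigenvectors away from thresholds, by a contradiction argument on the tail, is modelled on \cite{FH}.

Section 2 defines the model and states the results. Section 3 contains the estimates in the transverse plane, and Section 4 applies them to the boson amplitude. Section 5 relates the outcome to thresholds, and Section 6 shows that the threshold set is small. The main theorem is proved in Section 7. Routine bounds are collected in the appendix.

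\section{Preliminaries and Results}

\subsection{Hamiltonian}

Let $\F$ be the symmetric Fock space over $\fh=L^2(\R^3)$, with number operator $\mathcal N$. We write $k=(k_\perp,\ka)$ for the boson momentum and put $\om(k)=(k^2+m^2)^{1/2}$. The electron has unit mass, position $X=(x,x_3)\in\R^2\times\R$ and momentum $(p,p_3)$. On $\Hi_{\rm tot}=L^2(\R^3)\otimes\F$ we consider
\[
H=\tfrac12(\Pi^2+p_3^2)+\dG(\om)+\phi(e^{-ik\cdot X}G),\qquad \Pi=p-A(x),\quad A(x)=\tfrac B2(-x_2,x_1),
\]
where $\phi(g)=a^*(g)+a(g)$. The coupling constant is included in $G$.

\begin{condition}\label{cond}
$m>0$, $B\neq0$ and $G\in\mathcal S(\R^3)$.
\end{condition}

The operator $H$ is self-adjoint on the domain of its free part, and $\Sigma_0=\inf\sigma(H)$ is finite. It commutes with $P=p_3+\dG(\ka)$. The Lee--Low--Pines transformation in $x_3$ gives $H\simeq\int^\oplus H(\xi)\,d\xi$, where on $\Hi=L^2(\R^2)\otimes\F$
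\[
H(\xi)=\tfrac12(\Pi^2+V(\xi)^2)+\dG(\om)+\phi(G_x),\qquad V(\xi)=\xi-\dG(\ka),\quad G_x=e^{-ik_\perp\cdot x}G .
\]
Here $V(\xi)=\partial_\xi H(\xi)$ is the longitudinal velocity of the electron.

The pseudomomentum $K=p+A(x)+\dG(k_\perp)$ commutes with $H(\xi)$ and $V(\xi)$, and $[K_1,K_2]=-iB$. Let $\Hi_0$ be the lowest eigenspace of $K^2$. By the Stone--von Neumann theorem $\Hi\simeq L^2(\R)\otimes\Hi_0$, and $H(\xi)$ and $V(\xi)$ act on the second factor. The identity
\begin{equation}\label{tube}
2A(x)=K-\Pi-\dG(k_\perp)
\end{equation}
shows that the energy and $K$ together control $x$. We use the weights
\[
\Lambda=1+\Pi^2+x^2+\dG(\om),\qquad \Lambda_1=\la x\ra+\dG(\om_0),\qquad \om_0(\ka)=(\ka^2+m^2)^{1/2},
\]
and put $\mathcal D=\bigcap_nD(\Lambda^n)$ and $v(\ka)=\om_0'(\ka)$. A \emph{state} $\rho$ is a density matrix on $\Hi$, and $\rho(O)$ is the expectation of $O$.

\subsection{Extended Hamiltonian}

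We replace $k_\perp$ by the variable $q\in\R^2$ defined by $k_\perp=q\,(q^2+2\om_0(\ka))^{1/2}$. Then
\[
\om=q^2+\om_0(\ka),\qquad d^2k_\perp=2\om\,d^2q .
\]
The induced unitary map $\fh\to L^2(dq\,d\ka)$ preserves Schwartz functions. The operators $y=i\nabla_q$ and $z=i\partial_\ka$ serve as the transverse position of a boson and its longitudinal position relative to the electron. By the Kolmogorov--Riesz theorem, a family of states is precompact in trace norm if
\begin{equation}\label{compact}
\sup_\rho\rho(\Lambda)<\infty\qquad\text{and}\qquad\lim_{R\to\infty}\sup_\rho\rho\bigl(\dG(\one_{|y|+|z|\ge R})\bigr)=0 .
\end{equation}

Define $a$, from $\Hi$ to $\fh\otimes\Hi$, by $(a\Psi)(k)=a(k)\Psi$. Then $\la\Psi,\dG(b)\Psi\ra=\la a\Psi,b\,a\Psi\ra$. The pull-through formula reads
\begin{equation}\label{pull}
aH(\xi)=ha+G_x,\qquad h=-\Delta+h_0,\qquad h_0=\om_0(\ka)+H(\xi-\ka).
\end{equation}
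Here $\Delta=\Delta_y$, and $h_0$ acts on $L^2(\R_\ka;\Hi)$, so it commutes with all operators in the variable $y$. We have $h_0'=\partial_\ka h_0=v(\ka)-V(\xi-\ka)$.

For $\Psi$ of bounded energy the weak limits
\[
a_\pm\Psi=\operatorname*{w-lim}_{t\to\pm\infty}e^{ith}a\,e^{-itH(\xi)}\Psi
\]
exist. This follows from \eqref{pull} by Cook's method when $K^2$ is bounded on $\Psi$, and in general by density. The space $\cK_\pm(\xi)$ of \emph{asymptotic vacua} is the closure of the kernel of $a_\pm$. It reduces $H(\xi)$ and is invariant under $e^{ib\cdot K}$, $b\in\R^2$.

\subsection{Structure of the spectrum}

We attach to each energy-momentum point a set of velocities. Put $\V(\xi,E)=\emptyset$ for $E<\Sigma_0$, and define recursively
\begin{align*}
\V_\pp(\xi,E)&=\{\la\psi,V(\xi)\psi\ra\mid\psi\in\Hi_0,\ \|\psi\|=1,\ H(\xi)\psi=E\psi\},\\
\V_\thr(\xi,E)&=\{v(\ka)\mid\ka\in\R,\ v(\ka)\in\V(\xi-\ka,E-\om_0(\ka))\},\\
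\V(\xi,E)&=\text{the closed convex hull of }\V_\pp(\xi,E)\cup\V_\thr(\xi,E).
\end{align*}
The recursion terminates because $\om_0\ge m$. These sets are bounded, uniformly for $E$ bounded above. We also regard $\V_\pp$, $\V_\thr$ and $\V$ as sets of triples $(\xi,E,v)$. Let $\T_\thr$ and $\T$ be the projections of $\V_\thr$ and $\V$ to the $(\xi,E)$-plane. The points of $\T_\thr$ are the \emph{thresholds}. We have $\T=\Sigma_\pp\cup\T_\thr$, where $\Sigma_\pp$ is the set of $(\xi,E)$ such that $E$ is an eigenvalue of $H(\xi)$.

\begin{theorem}\label{thm-spec}
Assume Condition \ref{cond}. The sets $\V$ and $\T$ are closed, and every section $\T(\xi)$ has Hausdorff dimension zero. If $\Sigma_\pp\setminus\T_\thr$ is covered by countably many graphs of real analytic functions, then every $\T(\xi)$ is countable.
\end{theorem}

\subsection{Results}

Let $\Hi_{\rm s}(\xi)$ be the singular subspace of $H(\xi)$, and let $\Hi_{\rm s}=\int^\oplus\Hi_{\rm s}(\xi)\,d\xi$ be the space of dressed electrons.

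\begin{theorem}\label{thm-main}
Assume Condition \ref{cond}.
\begin{enumerate}
\item[(a)] For every $\xi\in\R$ we have $\cK_+(\xi)=\cK_-(\xi)=\Hi_{\rm s}(\xi)=\Ran\one_{\T(\xi)}(H(\xi))$.
\item[(b)] For $\Psi\in\Hi_{\rm s}$ of bounded energy and $f_i\in C_0^\infty(\R^3)$ the limits
\[
\Omega^\pm\bigl(\Psi\otimes a^*(f_1)\cdots a^*(f_n)|0\ra\bigr)=\lim_{t\to\pm\infty}e^{itH}a^*(e^{-it\om}f_1)\cdots a^*(e^{-it\om}f_n)e^{-itH}\Psi
\]
exist. They define unitary operators $\Omega^\pm\colon\Hi_{\rm s}\otimes\F\to\Hi_{\rm tot}$. The scattering operator $(\Omega^+)^*\Omega^-$ is unitary.
\end{enumerate}
\end{theorem}

\begin{corollary}
If $\Sigma_\pp\setminus\T_\thr$ is covered by countably many graphs of real analytic functions, then no $H(\xi)$ has singular continuous spectrum. In that case AC holds at all energies with the bound states defined as in \cite{DM}.
\end{corollary}

Discrete eigenvalues of $H(\xi)|_{\Hi_0}$ always lie on analytic graphs, so this hypothesis concerns only embedded eigenvalues.

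\section{Transverse propagation estimates}

Let $\mathfrak K$ be a separable Hilbert space, and fix integers $N\ge1$ and $M\ge4$. We consider bounded continuous functions $U\colon\R\to L^2(\R^2;\mathfrak K)$ with
\[
\cL U=S,\qquad\cL=i\partial_t+\Delta,\qquad\sup_t\|\la y\ra^MS(t)\|<\infty .
\]
The weak limits $U_\pm$ of $e^{-it\Delta}U(t)$ as $t\to\pm\infty$ exist by Cook's method. Put $w(y)=|y|^N\la y\ra^{-N-1/2}$ and $\nu=\delta_0+\la t\ra^{-2}dt$. We measure the solution, its radiation and its source by
\begin{gather*}
X(U)^2=\int\|wU(t)\|^2\nu(dt),\qquad D(U)^2=\sum_\pm\int\|\la y\ra^{-2}e^{it\Delta}U_\pm\|^2\nu(dt),\\
\sigma(S)^2=\int\||y|^MS(t)\|^2\la t\ra^{-2}dt .
\end{gather*}
Both $X$ and $\sigma$ allow large contributions near $y=0$. For test functions $\Theta$ we have Green's identity
\begin{equation}\label{green}
\int_{t_1}^{t_2}\bigl(\la\cL\Theta,U\ra-\la\Theta,S\ra\bigr)dt=-i\,\la\Theta,U\ra\big|_{t_1}^{t_2}.
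\end{equation}
We also need the local smoothing estimate
\begin{equation}\label{smooth}
\int\|\la y/R\ra^{-2}e^{it\Delta}g\|^2dt\le CR^2\|g\|^2 .
\end{equation}
For $R=1$ it follows by duality from Plancherel's theorem in $t$, because the elements of $\la y\ra^{-2}L^2$ have bounded Fourier transforms. The general case follows by scaling.

Fix a smooth radial $\zeta$ on $\R^2$ which vanishes on the disc of radius $1/8$ and equals one outside the disc of radius $1/4$. The first lemma controls high transverse momenta.

\begin{lemma}\label{enss}
Let $L\ge8$ and let $O\subset\{|y|\ge1/2\}$ be measurable. There are operators $A_\pm$, bounded uniformly in $L$, with $A_++A_-=\zeta(q/L)\one_O$ and
\begin{equation}\label{out}
\|\one_{|y|\le(1+t)/4}\nabla^\beta e^{\pm it\Delta}A_\pm\|\le C_nL^{-1}\la t\ra^{-n},\qquad t\ge0,\ |\beta|\le1,\ n\in\mathbb N .
\end{equation}
If $O$ is bounded, then $A_\pm^*\la y\ra^2$ is bounded. Moreover
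\[
\|\one_O\zeta(q/L)\zeta(y)U(0)\|\le CL^{-1}X(U)+C\sigma(S)+\|A_+^*U_+\|+\|A_-^*U_-\| .
\]
\end{lemma}

\begin{proof}
Cut $O$ into finitely many pieces $O_\alpha$, each in a sector of opening $1/10$ about a unit vector $e_\alpha$. Write $\zeta(q/L)=m_\alpha^+(q)+m_\alpha^-(q)$, with symbols of order zero supported in $\pm q\cdot e_\alpha\ge-|q|/10$. Put $A_\pm=\sum_\alpha m_\alpha^\pm(q)\one_{O_\alpha}$. The claim for bounded $O$ is clear.

For $y'\in O_\alpha$, $q\in\operatorname{supp}m_\alpha^\pm$ and $t\ge0$ we have $|q|\ge1$ and $|y'\pm2tq|\ge\frac35(|y'|+2t|q|)$. If $|y|\le(1+t)/4$, it follows that $|y-y'\mp2tq|\ge\frac1{10}(|y'|+t|q|)$. Each integration by parts in the kernel of $e^{\pm it\Delta}m_\alpha^\pm(q)$ thus gains a factor $|q|^{-1}(|y'|+t)^{-1}$. This proves \eqref{out}.

Apply \eqref{green} on $\pm t\ge0$ to $\Theta=\zeta(y)e^{it\Delta}A_\pm g$ with $\|g\|=1$. Then $\cL\Theta=[\Delta,\zeta]e^{it\Delta}A_\pm g$ is supported in $1/8\le|y|\le1/4$ and is bounded by \eqref{out}. Also $\||y|^{-M}\Theta(t)\|\le C\la t\ra^{-2}$, and the boundary term at infinity is $\la A_\pm g,U_\pm\ra$. Adding the two resulting bounds gives the last claim.
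\end{proof}

Let $\mathbb A=\{1<|y|<2\}$. Fix an orthonormal basis of $L^2(\mathbb A)$ in $C_0^\infty(\mathbb A)$, and let $\pi^r$ be the projection onto its first $r$ elements.

\begin{corollary}\label{finite}
For $\delta>0$ there are $r_0=r_0(\delta,N)$ and $C$ such that for $r\ge r_0$
\[
\|(\one_{\mathbb A}-\pi^r)U(0)\|\le\delta X(U)+C(D(U)+\sigma(S)).
\]
\end{corollary}

\begin{proof}
We have $\one_{\mathbb A}=\one_{\mathbb A}\zeta(y)$. Use Lemma \ref{enss} with $O=\mathbb A$ and $L$ large. The remaining operator $\one_{\mathbb A}(1-\zeta(q/L))\zeta(y)w^{-1}$ is Hilbert--Schmidt, so its product with $\one_{\mathbb A}-\pi^r$ tends to zero in norm.
\end{proof}

The next estimate is the main new tool. It says that a point source which does not radiate, and which is switched off during some time interval, produces no field at any time.

\begin{proposition}\label{uc}
Let $I$ be a non-empty bounded open interval, $r\in\mathbb N$ and $\delta>0$. There is $C$ such that
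\[
\|\pi^rU(0)\|\le\delta X(U)+C\bigl(D(U)+\sigma(S)+\|S\|_{L^2(I\times\R^2)}\bigr).
\]
\end{proposition}

\begin{proof}
The squared inequality can be summed over a basis of $\mathfrak K$, so let $\mathfrak K=\mathbb C$. If the claim fails, there are solutions $U_n$ with $\|\pi^rU_n(0)\|=1$ and $X(U_n)$ bounded, for which the other three terms tend to zero. We may assume that $wU_n$ converges weakly in $L^2(\la t\ra^{-2}dt\,dy)$ to some $wU$. For $g\in C_0^\infty(\mathbb A)$ the equation shows that $\la g,U_n(t)\ra$ is bounded in $H^1(-1,1)$. So we get a contradiction once we prove $U=0$. In the rest of the proof, pairings of functions of $(t,y)$ include the integral over $t$.

\emph{Step 1: the source at the origin.} Fix $\ell\in\mathbb Z$, and put $Y(y)=|y|^{|\ell|}e^{i\ell\arg y}$ and $n_0=N+M$. A smooth function $\Theta$ of angular momentum $\ell$ has a Taylor series $Y\sum_kf_k(t)|y|^{2k}$. We call $f_0$ its leading coefficient, and we call $\Theta$ \emph{flat} if $f_k=0$ for $k<n_0$. The function $\cL\Theta$ is flat exactly when
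\[
if_k'+4(k+1)(k+1+|\ell|)f_{k+1}=0\qquad\text{for }k<n_0 .
\]
Given $f_0=f\in\mathcal S(\R)$, solve this recursion and put $Tf=(1-\zeta)Y\sum_{k\le n_0}f_k|y|^{2k}$. Since $\cL Tf$ is a flat Schwartz function,
\[
b(f)=\la\cL Tf,U\ra=\lim_n\la\cL Tf,U_n\ra=\lim_n\la Tf,S_n\ra
\]
defines an antilinear tempered distribution. It vanishes on $I$.

\emph{Step 2: the source vanishes.} Let $\Theta(t)=e^{it\Delta}\gamma(t)$, where $\gamma(t)$ has angular momentum $\ell$ and is constant near $t=\pm\infty$. Assume that $\hat\gamma$ is smooth in $(t,q)$, with $q$-support in a fixed compact subset of $\R^2\setminus\{0\}$. Then $\Theta$ and its derivatives decay rapidly in $t$, locally in $y$, so the leading coefficient $f$ is a Schwartz function.

Suppose that $\cL\Theta$ is flat. Then $\Theta-Tf$ is flat, and $\||y|^{-M}(\Theta-Tf)(t)\|\le C\la t\ra^{-2}$. Apply \eqref{green} to $\Theta-Tf$ and $U_n$ on the whole line. The source term is $O(\sigma(S_n))$, and the boundary terms $\la\gamma(\pm\infty),U_{n,\pm}\ra$ are $O(D(U_n))$. Hence
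\begin{equation}\label{bf}
\la\cL\Theta,U\ra=b(f).
\end{equation}
Take $\gamma$ constant, with $\hat\gamma(q)=Y(q)\beta(q^2)$ and $\beta\in C_0^\infty(0,\infty)$. Then $\cL\Theta=0$, and $f(t)$ is a non-zero multiple of $\int e^{-its}s^{|\ell|}\beta(s)\,ds$. By \eqref{bf}, the Fourier transform of $b$ is supported in a half-line. So $b$ is the boundary value of a function holomorphic in a half-plane. As it vanishes on $I$, we get $b=0$.

\emph{Step 3: the field vanishes.} Let $\alpha\in C_0^\infty(\R)$, and let $g$ be flat, of angular momentum $\ell$, with $\hat g\in C_0^\infty(\R^2\setminus\{0\})$. Choosing $\gamma'(t)=-i\alpha(t)e^{-it\Delta}g$ in \eqref{bf} gives $\la\alpha g,U\ra=0$.

Let $F$ be the component of angular momentum $\ell$ of $\int\bar\alpha(t)U(t)\,dt$. Since $wF\in L^2$, it extends across the origin to a tempered distribution of the same angular momentum. This distribution annihilates every $g$ with $\hat g\in C_0^\infty(\R^2\setminus\{0\})$ that satisfies finitely many conditions $\partial^\beta g(0)=0$. It is therefore a polynomial plus a combination of derivatives of the delta function. Since $w\sim|y|^{-1/2}$ at infinity, the polynomial is zero. As $\ell$ and $\alpha$ were arbitrary, $U=0$.
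\end{proof}

\section{The velocity of distant bosons}

Put $|\psi|_M=\|\Lambda^M\psi\|+\|\la y,z\ra^Ma\psi\|$. Let $\xi$ vary in a compact set, and fix a compact energy interval $I_0$. We use two kinds of \emph{regular solutions}.
\begin{enumerate}
\item[(A)] $\Psi(t)=e^{-itH(\xi)}\Psi$, where $\|\Psi\|\le1$ and $\Psi\in\Ran\one_{I_0}(H(\xi))\one_{[0,K_0]}(K^2)$ for a fixed $K_0$. We put $f=0$.
\item[(B)] $\Psi(t)=e^{-itE}\psi$, where $E\in I_0$ and $\psi\in\mathcal D\cap\Hi_0$. We put $f=(H(\xi)-E)\psi$ and require $\|\psi\|+|f|_{M'}\le1$.
\end{enumerate}
In every estimate involving an exponent $M$, it is understood that $M'$ is large enough in terms of $M$. By \eqref{pull}, the amplitude $u(t)=a\Psi(t)$ solves
\begin{equation}\label{ueq}
i\partial_tu=hu+J,\qquad J(t)=G_x\Psi(t)-e^{-itE}af .
\end{equation}
Let $u_\pm$ be the weak limits of $e^{ith}u(t)$. They equal $a_\pm\Psi$ in case (A) and vanish in case (B).

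For $j\ge0$ let $\one_j$ and $\pi_j=\pi_j^r$ be the projections on $\fh$ obtained from $\one_{\mathbb A}$ and $\pi^r$ by dilating $y$ by $2^j$. A boson in $\Ran\pi_j$ is said to have \emph{level} $j$. Put $\pi_{\ge j}=\sum_{l\ge j}\pi_l$. Removing from $H(\xi)$ the operator
\begin{equation}\label{Rj}
R_j=\dG(b_j)+\phi(\pi_{\ge j}G_x),\qquad b_j=q^2-(1-\pi_{\ge j})q^2(1-\pi_{\ge j}),
\end{equation}
freezes the bosons of level at least $j$. The operator $b_j$ is supported in $|y|\ge2^j$, and
\begin{equation}\label{Rjbound}
\|b_j\|\le C_r4^{-j},\qquad\|\pi_{\ge j}G_x\|_\fh\le C_M2^{-jM}\la x\ra^M .
\end{equation}

Let $\fc_j$ be the unordered list of the pairs (level, $\ka$) of the bosons of level at least $j$. These observables commute with each other and with $V=V(\xi)$. A state $\rho$ therefore defines a joint probability law for them, with expectation $\Ex$.

\begin{definition}
The \emph{defect} of $\rho$ at level $j$ is
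\[
d_j(\rho,r)=\rho\bigl(\dG(\one_j-\pi_j)\bigr)+\Ex\sum_{i\text{ of level }j}\bigl|\Ex(V\mid\fc_j)-v(\ka_i)\bigr| .
\]
\end{definition}

The second term is the supremum of $\Ex\sum_iF(\ka_i,\fc_j\setminus i)(V-v(\ka_i))$ over real measurable $F$ with $|F|\le1$. This formula extends $d_j$ to unnormalized states and vectors. It also exhibits any sum of defects as a supremum of expectations of operators which commute with $\dG(\om_0)$ and are bounded by $C\dG(\om_0)^2$. Hence, for any set $\mathcal J$ of levels,
\begin{equation}\label{cont}
\sum_{j\in\mathcal J}d_j(\rho,r)\le\sum_{j\in\mathcal J}d_j(\rho',r)+C\|\rho-\rho'\|_1^{1/2},\qquad
\sum_{j\in\mathcal J}d_j(\rho,r)\le C\Bigl(\sum_{j\in\mathcal J}\rho(\dG(\one_j))\Bigr)^{1/2}.
\end{equation}
Here $C$ depends only on the fourth moments of $\dG(\om_0)$, and not on $r$.

For a regular solution put
\[
X_j(t)^2=\int\|w(2^{-j}y)u(t+4^j\tau)\|^2\nu(d\tau),\quad
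D_j(t)^2=\sum_\pm\int\|\la2^{-j}y\ra^{-2}e^{i(t+4^j\tau)\Delta}u_\pm\|^2\nu(d\tau).
\]
A bar denotes the average over $t\in[0,T]$, and $\rho_T$ is the average of $|\Psi(t)\ra\la\Psi(t)|$. If $4^j\le L^2T$, the resulting distribution of $t+4^j\tau$ has density at most $C_LT^{-1}\la\,\cdot\,/T\ra^{-2}$. Since $\sum_jw(2^{-j}y)^2\le C$, this and \eqref{smooth} give
\begin{equation}\label{avg}
\sum_{4^j\le L^2T}\overline{X_j^2}\le C_L\sup_t\|u(t)\|^2,\qquad\overline{D_j^2}\le C\,4^jT^{-1}\sum_\pm\|u_\pm\|^2 .
\end{equation}

\begin{proposition}\label{defect}
Let $\delta>0$ and $N,M\in\mathbb N$. There is $r_0=r_0(\delta,N)$, and for each $r\ge r_0$ a constant $C$, such that all regular solutions satisfy
\[
d_j(\rho_T,r)\le\delta\,\overline{X_j^2}+C\,\overline{D_j^2}+C2^{-jM}+\delta\,4^jT^{-1},\qquad j\ge0,\ T>0 .
\]
In case (B) the last term can be omitted, and $D_j=0$.
\end{proposition}

\begin{proof}
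Put $R=2^j$. We may assume that $R$ is large. For fixed $t_0$ the function
\[
U(\tau,y)=R\,e^{iR^2\tau h_0}u(t_0+R^2\tau,Ry)
\]
is of the type studied in Section 3, with $\mathfrak K=L^2(\R_\ka;\Hi)$. We have $X(U)=X_j(t_0)$ and $D(U)=D_j(t_0)$. Using Section 3 with a larger exponent, Lemma \ref{app}(a) gives $\sigma(S)=O(R^{-M})$. Corollary \ref{finite} now bounds the first term of $d_j$, and fixes $r_0$.

The second term is the supremum over $F$ of $|\overline{\la\pi_ju,Fh_0'\pi_ju\ra}|$. Here $F$ is a function of the momentum $\ka$ of the removed boson and of the configuration $\fc_j$ of the others. Take $\chi$ as in Lemma \ref{app}(b), and put $\varphi(t)=\pi_j\chi(h_0)u(t)$. Up to $O(R^{-M})$ we must bound the average of
\[
\mu(t)=\la F\varphi(t),h_0'\varphi(t)\ra .
\]
Note that $h_0'$ is bounded on spectral subspaces of $h_0$ of bounded energy. Write $\varphi=\varphi(t_0)$, so that $\|\varphi\|\le CX_j$. Let $0<\eps<\eta<1$ and $t_1=\eta R^2$.

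\emph{Step 1: replacing the velocity by its mean.} By \eqref{ueq},
\[
\|(i\partial_t-h_0)\varphi(t)\|\le C_rR^{-2}\|\one_ju(t)\|+O(R^{-M-2}).
\]
Thus $\varphi(t_0+t)$ differs from $e^{-ith_0}\varphi$ by at most $C_r\eta^{1/2}X_j+O(R^{-M})$ for $0\le t\le t_1$. Next, $F$ commutes with $h_0-R_j$. By \eqref{Rjbound} and the energy bounds of the appendix,
\[
\|[h_0,F]e^{-ith_0}\varphi\|\le C_rR^{-2}\|\varphi\|+O(R^{-M-2}).
\]
So $F$ can be commuted through $e^{-ith_0}$ with an error of the same size as before. We obtain
\begin{equation}\label{mean}
\frac1{t_1}\int_0^{t_1}\mu(t_0+t)\,dt=\la F\varphi,W\varphi\ra+O(C_r\eta^{1/2}X_j^2)+O(R^{-M}),
\end{equation}
where
\[
W=\frac1{t_1}\int_0^{t_1}e^{ith_0}h_0'e^{-ith_0}dt=\frac1{t_1}\bigl(e^{it_1h_0}ze^{-it_1h_0}-z\bigr).
\]

\emph{Step 2: the longitudinal distance is small.} Put $Z=\one_{|z|\ge\eps R^2}$. For $s\in\{0,t_1\}$, apply Proposition \ref{uc} to $Ze^{-ish_0}\chi(h_0)U$. Its source is a rescaling of $Ze^{i(R^2\tau-s)h_0}\chi(h_0)J$. By Lemma \ref{app}(a),(c), this is $O(R^{-M})$ on an interval $|\tau-sR^{-2}|<c\eps$. The interval does not depend on $R$. Hence for any $\delta'>0$
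\[
\|Z\varphi\|+\|Ze^{-it_1h_0}\varphi\|\le\beta:=\delta'X_j+C(D_j+R^{-M}).
\]

\emph{Step 3: the mean relative velocity is small.} Take $\tilde\chi\in C_0^\infty(\R;[0,1])$ with $\tilde\chi\chi=\chi$, and put $\varphi'=\tilde\chi(h_0)(1-Z)\varphi$. Then $\|\varphi-\varphi'\|\le\beta$. By Lemma \ref{app}(c),
\[
\|z\varphi'\|\le C\eps R^2\|\varphi\|,\qquad\|z^2e^{-it_1h_0}\varphi'\|\le Ct_1^2\|\varphi\| .
\]
The Cauchy--Schwarz inequality gives $\|zZe^{-it_1h_0}\varphi'\|^2\le Ct_1^2\beta\|\varphi\|$. Therefore
\[
\|W\varphi\|\le C\bigl(\beta+\eps\eta^{-1}\|\varphi\|+(\beta\|\varphi\|)^{1/2}\bigr).
\]
Choose first $\eta$, then $\eps$, then $\delta'$ small. The left side of \eqref{mean} is then bounded by $\delta X_j^2+CD_j^2+CR^{-M}$. Its average over $t_0\in[0,T]$ differs from $\bar\mu$ by at most $C\eta R^2/T$. In case (B) there is no difference, because $\mu$ is constant.
\end{proof}

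\section{Slow sequences and thresholds}

\begin{definition}
A sequence of states $\rho_n$, with momenta $\xi_n\to\xi$, is \emph{slow at} $(\xi,E)$ if $\rho_n((H(\xi_n)-E)^2)\to0$, $\sup_n\rho_n(\Lambda_1^4)<\infty$, and
\[
\inf_r\ \lim_{j_0\to\infty}\ \limsup_{n\to\infty}\ \sum_{j\ge j_0}d_j(\rho_n,r)=0 .
\]
\end{definition}

\begin{proposition}\label{slow}
Suppose that the part of $\V$ with energy at most $E-m$ is closed. Let $\rho_n$ be slow at $(\xi,E)$.
\begin{enumerate}
\item[(a)] Every limit point of $\rho_n(V(\xi_n))$ lies in $\V(\xi,E)$. In particular $(\xi,E)\in\T$.
\item[(b)] If $(\xi,E)\notin\T_\thr$, then $\rho_n(\dG(\one_{|y|\ge R_n}))\to0$ whenever $R_n\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may pass to subsequences freely. Assume that $\rho_n(\dG(\one_j))$ converges for each $j$. The limits are summable, so we can choose $j_n\to\infty$ slowly enough that
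\begin{equation}\label{gap}
\lim_{R\to\infty}\limsup_n\rho_n\bigl(\dG(\one_{R\le|y|\le2^{j_n}})\bigr)=0 .
\end{equation}
Then choose $r_n$ by a diagonal argument so that
\begin{equation}\label{dzero}
\sum_{j\ge j_n}d_j(\rho_n,r_n)\to0,\qquad C_{r_n}4^{-j_n}\to0 .
\end{equation}
Bosons of level at least $j_n$ are called \emph{far}. The electron together with the other bosons is the \emph{core}.

\emph{Step 1: longitudinal tightness.} We claim that for fixed $R$
\begin{equation}\label{ztight}
\lim_{R'\to\infty}\limsup_n\rho_n\bigl(\dG(\one_{|y|\le R}\one_{|z|\ge R'})\bigr)=0 .
\end{equation}
By \eqref{tube}, $\rho_n(K^2)$ is bounded. So, up to an arbitrarily small error, $\rho_n$ is a mixture of initial data of type (A). For fixed $T$ it may be replaced by its time average over $[0,T]$, because its energy concentrates at $E$. Now
\[
u(t)=e^{-ith}u(0)-i\int_0^te^{-i(t-s)h}J(s)\,ds .
\]
By \eqref{smooth}, the first term contributes at most $CR^2/T$. The second is uniformly tight in $z$ for $t\le T$, by an energy cutoff and Lemma \ref{app}(a),(c). Letting $T\to\infty$ last proves \eqref{ztight}.

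\emph{Step 2: the core is close to an eigenstate.} Factorize $\F$ into the Fock spaces of the core bosons and of the far bosons, and regard both as subspaces of $\F$. This gives an isometry $\mathcal I\colon\Hi\to\Hi\otimes\F$. Given the far configuration $\fc=\fc_{j_n}$, let $\varsigma$ be the conditional state on the first factor. Put
\[
\lambda=\xi_n-\sum_{\rm far}\ka_i,\qquad e=E-\sum_{\rm far}\om_0(\ka_i).
\]
Then $\Ex(V\mid\fc)=\varsigma(V(\lambda))$. The difference $\mathcal I(H(\xi_n)-E)-(H(\lambda)-e)\mathcal I$ contains only terms with $q^2\pi_{\ge j_n}$, its adjoint, or $\pi_{\ge j_n}G_x$. As in \eqref{Rjbound}, it is bounded relative to $\Lambda_1^2$ with constant $C_{r_n}4^{-j_n}+C2^{-j_n}$. Hence
\[
\Ex\,\varsigma\bigl((H(\lambda)-e)^2\bigr)\to0 .
\]
By \eqref{gap}, \eqref{dzero} and \eqref{ztight} we also have $\lim_R\limsup_n\Ex\,\varsigma(\dG(\one_{|y|+|z|\ge R}))=0$.

Consider the set
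\[
\cC=\bigl(\{(\xi,E)\}\times\V(\xi,E)\bigr)\cup\{(\lambda,e,v)\in\V\mid e\le E-m,\ |\lambda-\xi|\le E-e\}.
\]
It is compact, and its fibers over the $(\lambda,e)$-plane are convex. We claim that the distance from $(\lambda,e,\Ex(V\mid\fc))$ to $\cC$ tends to zero in probability.

Suppose not. By Chebyshev's inequality we can then pick, along a subsequence, configurations at a fixed positive distance from $\cC$ such that the states $\varsigma_n$ satisfy \eqref{compact} and $\varsigma_n((H(\lambda_n)-e_n)^2)\to0$. A further subsequence converges to a state supported in an eigenspace $\ker(H(\lambda)-e)$. The expectations of $V$ converge as well, since the second moments are bounded. So the limiting triple lies in $\V$, and hence in $\cC$. This is a contradiction.

\emph{Step 3: putting the far bosons back.} Let $\mathfrak F_s$ be the $\sigma$-algebra which records the bosons on the $s$ highest occupied far levels. If fewer than $s$ levels are occupied, it records this fact and all of $\fc$. Let $\mathbf z_s$ be $(\xi_n,E)$ minus the sum of $(\ka_i,\om_0(\ka_i))$ over the recorded bosons, and put $v_s=\Ex(V\mid\mathfrak F_s)$. We show by downward induction that
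\begin{equation}\label{down}
\operatorname{dist}\bigl((\mathbf z_s,v_s),\cC\bigr)\to0\quad\text{in probability.}
\end{equation}
For $s>(E-\Sigma_0)/m$ this is Step 2, which also shows that fewer than $s$ levels are occupied with probability tending to one.

Assume \eqref{down} for some $s\ge1$. On the event that the $s$-th highest occupied level is $j$, we have $v_s=\Ex(V\mid\fc_j)$. By \eqref{dzero}, all bosons on that level satisfy $v(\ka_i)-v_s\to0$ in probability. By definition, $\V$ is invariant under adding a boson of the same velocity. Compactness therefore shows that $(\mathbf z_{s-1},v_s)$ approaches $\cC$ in probability. This also holds when fewer than $s$ levels are occupied, since then $\mathbf z_{s-1}=\mathbf z_s$.

Now $\mathbf z_{s-1}$ is $\mathfrak F_{s-1}$-measurable, $v_{s-1}=\Ex(v_s\mid\mathfrak F_{s-1})$, and $v_s$ is bounded in $L^2$. Since $\cC$ is compact with convex fibers, an average in $v$ of points near $\cC$ over a fixed base point is again near $\cC$, uniformly in the base point. This proves \eqref{down} for $s-1$.

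The case $s=0$ is (a). If far bosons are present with probability not tending to zero, the step $s=1$ produces an element of $\V_\thr(\xi,E)$. So in case (b) that probability tends to zero. As $\rho_n(\mathcal N^2)$ is bounded, (b) follows from \eqref{gap} and \eqref{dzero}.
\end{proof}

\section{Structure of the threshold set}

\subsection{Closedness and decay}

\begin{lemma}\label{closed}
The sets $\V$ and $\T$ are closed.
\end{lemma}

\begin{proof}
Suppose that $\V$ is closed up to energy $E_1$. Then $\V_\thr$ is closed up to energy $E_1+m$. Let $\psi_n\in\Hi_0$ be normalized eigenvectors at points $(\xi_n,E_n)\to(\xi,E)$ with $E\le E_1+m$. They are of type (B) with $f=0$, and $\sum_jX_j^2\le C$. By Proposition \ref{defect} they form a slow sequence. Proposition \ref{slow}(a) shows that the limit points of $\V_\pp$ lie in $\V$. The fibers of $\V$ are bounded intervals whose endpoints are approximated by $\V_\pp\cup\V_\thr$. So $\V$ is closed up to energy $E_1+m$, and the claim for $\V$ follows by induction. The set $\T$ is closed because the fibers are locally uniformly bounded.
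\end{proof}

From now on Proposition \ref{slow} is available at all energies.

\begin{proposition}\label{decay}
Let $(\xi_0,E_0)\notin\T_\thr$ and $M\in\mathbb N$. There are $M'$, $C$ and a neighbourhood of $(\xi_0,E_0)$ in which
\[
|\psi|_M\le C\bigl(\|\psi\|+|(H(\xi)-E)\psi|_{M'}\bigr),\qquad\psi\in\mathcal D\cap\Hi_0 .
\]
\end{proposition}

\begin{proof}
We normalize $\psi$ as in (B) and put $u=a\psi$. We first prove the transverse bound $p(j):=\|\one_{|y|\ge2^j}u\|\le C2^{-Mj}$.

\emph{Step 1: choice of a scale.} If this bound fails, there are $(\xi_n,E_n)\to(\xi_0,E_0)$ and vectors $\psi=\psi_n$ with $2^{Mj}p(j)\ge n$ for some $j$. Let $j_*=j_*(n)$ be the least such $j$, and put $p=p(j_*)$. Then
\[
j_*\to\infty,\qquad p\ge2^{-Mj_*},\qquad p(j)\le2^{M(j_*-j)}p\quad\text{for }j\le j_* .
\]
With $N=M+1$ this gives $\sum_{j\ge j_*-l}X_j^2\le C4^{Ml}p^2$. Proposition \ref{defect}, with exponent $2M+1$, yields
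\begin{equation}\label{outer}
\lim_{r\to\infty}\limsup_n\ p^{-2}\sum_{j\ge j_*-l}d_j(\psi,r)=0\qquad\text{for each }l\ge0 .
\end{equation}

\emph{Step 2: the tail is an approximate eigenvector.} Let $Q_r$ be the projection onto the configurations with a boson of level at least $j_*$. Let $Q_\infty$ be the projection onto those with a boson in $|y|\ge2^{j_*}$. Then $Q_r$ increases with $r$, and
\[
\|(Q_\infty-Q_r)\psi\|^2\le\sum_{j\ge j_*}d_j(\psi,r).
\]
Since $Q_\infty\le\dG(\one_{|y|\ge2^{j_*}})$, Lemma \ref{app}(d) gives $\|\Lambda_1^2Q_\infty\psi\|\le Cp$. Also $p^2\le\|Q_\infty\psi\|\,\|\mathcal NQ_\infty\psi\|$, so $\|Q_\infty\psi\|\ge cp$.

We have $(H(\xi_n)-E_n)Q_r\psi=Q_rf+[R_{j_*},Q_r]\psi$. The vector $Q_rf$ and the contribution of the field operator in \eqref{Rj} are $O(2^{-(M+2)j_*})$. The operator $\dG(b_{j_*})$ vanishes on $\ker Q_\infty$. Hence
\begin{equation}\label{quasi}
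\|(H(\xi_n)-E_n)Q_r\psi\|\le C_r4^{-j_*}p .
\end{equation}
Let $r_n\to\infty$ so slowly that $C_{r_n}4^{-j_*}\to0$, and let $\Phi_n$ be $Q_{r_n}\psi$, normalized. This vector always has a boson in $|y|\ge2^{j_*}$. We get a contradiction to Proposition \ref{slow}(b) once we show that $\Phi_n$ is slow at $(\xi_0,E_0)$. Only the condition on the defects remains to be checked.

\emph{Step 3: the tail is slow.} Pass to a subsequence along which $\la\Phi_n,\dG(\one_{j_*-i})\Phi_n\ra$ converges for each $i\ge0$. Let $\delta>0$. Choose $l$ so that these limits sum to less than $\delta^2$ over $i>l$. Then choose $r\ge r_0(\delta,N)$ so that the upper limit in \eqref{outer} is less than $\delta^2$. Let $\Phi$ be $Q_r\psi$, normalized. For large $n$ we have $\|\Phi-\Phi_n\|\le C\delta$. We treat three ranges of levels, using an integer $l'>l$ to be chosen below.

Let $j\ge j_*-l$. If $j<j_*$, then $Q_r$ is a function of $\fc_j$. If $j\ge j_*$, then $Q_r=1$ whenever level $j$ is occupied. In both cases $d_j(Q_r\psi,r)\le d_j(\psi,r)$. So these defects of $\Phi$ sum to at most $C\delta^2$.

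Let $j_0\le j<j_*-l'$, and put $T=\delta4^{j_*}/C_r$. A cutoff in $H(\xi_n)$ and $K^2$ turns $\Phi$ into an initial vector of type (A), with error at most $\delta$. By \eqref{quasi}, the corresponding state $\rho_T$ is within $C\delta$ of $|\Phi\ra\la\Phi|$ in trace norm. By Proposition \ref{defect} and \eqref{avg}, for large $l'$
\[
\sum_{j_0\le j<j_*-l'}d_j(\rho_T,r)\le C\delta+C'4^{-l'}+C'2^{-j_0},
\]
where $C'$ depends on $\delta$ and $r$. We choose $l'$ and $j_0$ so that the right side is at most $C\delta$.

For $j_*-l'\le j<j_*-l$, the choice of $l$ and the second bound in \eqref{cont} show that the defects of $\Phi_n$ sum to at most $C\delta$ for large $n$.

The first bound in \eqref{cont} now gives $\limsup_n\sum_{j\ge j_0}d_j(\Phi_n,r)\le C\delta^{1/2}$, with $C$ independent of $\delta$. So $\Phi_n$ is slow, and the transverse bound is proved for every $M$.

\emph{Step 4: longitudinal decay.} Put $g(s)=\|\one_{|z|\ge s}\chi(h_0)u\|$, with $\chi$ from Lemma \ref{app}(b). By \eqref{ueq},
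\[
u=e^{-it(h-E)}u-i\int_0^te^{-it'(h-E)}J(0)\,dt' .
\]
Take $t=cs$ and apply $\one_{|z|\ge2s}\chi(h_0)$. By Lemma \ref{app}(a),(c), the integral contributes $O(s^{-M})$, and in the first term we may insert $\one_{|z|\ge s}$ in front of $\chi(h_0)u$. By the transverse bound with exponent $4M$, we may also insert $\one_{|y|\le s^{1/4}}$ on both sides of $e^{it\Delta}$. The operator so obtained has norm at most $Cs^{1/2}/t$. Thus
\[
g(2s)\le Cs^{-1/2}g(s)+Cs^{-M}.
\]
Iteration gives $g(s)\le Cs^{-M}$. As $M$ was arbitrary, Lemma \ref{app}(a),(b) completes the proof.
\end{proof}

\subsection{Smoothness of the mass shells}

\begin{proposition}\label{shells}
Let $k\in\mathbb N$. Except over a countable set of points $(\xi,E)$, the part of $\V_\pp$ over $\Sigma_\pp\setminus\T_\thr$ is covered by countably many curves $\xi\mapsto(\xi,S(\xi),S'(\xi))$ with $S\in C^k$.
\end{proposition}

\begin{proof}
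We work in $\Hi_0$, near a point $(\xi_*,E_*)\in\Sigma_\pp\setminus\T_\thr$. Sets bounded in $|\cdot|_1$ are precompact by \eqref{compact}. So Proposition \ref{decay} shows that the eigenprojection $P_*$ at this point has finite rank. It also gives, for each $M$ and in a smaller neighbourhood,
\begin{equation}\label{apriori}
|\varphi|_M\le C|(H(\xi)-E)\varphi|_{M'}\qquad\text{if }P_*\varphi=0 .
\end{equation}
Indeed, otherwise a normalized sequence would converge to an eigenvector at $(\xi_*,E_*)$ orthogonal to $\Ran P_*$.

Consider the nearby eigenvalues with the same multiplicity. By \eqref{apriori}, $P_*$ maps their eigenspaces bijectively onto $\Ran P_*$. Fix a unit vector $\psi_*\in\Ran P_*$, and let $\psi$ be the eigenvector with $P_*\psi=\psi_*$. By \eqref{apriori}, $\psi$ is close to $\psi_*$ in $|\cdot|_M$. Eigenvectors with the same $\xi$ and different $E$ are orthogonal. So these eigenvalues form the graph of a function $S$ on a subset of $\R$, and we may write $\psi=\psi(\xi)$.

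Apply the Leibniz rule for divided differences to $(H(\xi)-S(\xi))\psi(\xi)=0$:
\[
(H(\xi_0)-S(\xi_0))\,\psi[\xi_0,\dots,\xi_n]=-\sum_{i=1}^n(H-S)[\xi_0,\dots,\xi_i]\ \psi[\xi_i,\dots,\xi_n].
\]
The first divided difference of $H$ is $V((\xi_0+\xi_1)/2)$, the second is $1/2$, and the others vanish. By interpolation, $|V\varphi|_M\le C|\varphi|_{M'}$ for some $M'$.

Suppose that the divided differences of $S$ and $\psi$ of order less than $n$ are bounded, the latter in a sufficiently strong norm $|\cdot|_M$. Pair the identity with $\psi(\xi_0)$. The left side drops out, and $S[\xi_0,\dots,\xi_n]$ has the coefficient $\la\psi(\xi_0),\psi(\xi_n)\ra\approx1$. So it is bounded. Then \eqref{apriori} bounds $\psi[\xi_0,\dots,\xi_n]$, which lies in $\ker P_*$. Thus in a small neighbourhood all divided differences of order at most $k+1$ are bounded. By Whitney's theorem \cite{Wh}, $S$ has a $C^k$ extension.

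At a non-isolated point of the graph, the case $n=1$ gives $\la\psi,V\psi\ra=S'(\xi)\|\psi\|^2$ for every eigenvector $\psi$. The isolated points are countable. For each multiplicity, countably many of our neighbourhoods cover all the eigenvalues of that multiplicity.
\end{proof}

\subsection{Dimension of the threshold set}

Write $\dim_{\rm B}$ for the upper box dimension. It is subadditive under products, does not increase under Lipschitz maps, and bounds the Hausdorff dimension.

\begin{definition}
A subset of $\R^3$ is \emph{thin} if, for all $\eps>0$ and $k\ge1/\eps$, it is covered by countably many sets of the following types.
\begin{enumerate}
\item[(I)] A $C^k$ arc $t\mapsto(\xi,E,v)$, on a compact interval, with $E'=v\xi'$.
\item[(II)] $Z\times\R$, where $Z\subset\R^2$ is bounded and $\dim_{\rm B}Z\le\eps$.
\item[(III)] $\{(\mathbf z+n(\ka,\om_0(\ka)),v(\ka))\mid\mathbf z\in Z,\ \ka\in\R\}$, with $n\ge1$ and $Z$ as in (II).
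\end{enumerate}
\end{definition}

\begin{proof}[Proof of Theorem \ref{thm-spec}]
Closedness is Lemma \ref{closed}. Call a set $Y\subset\R^3$ a \emph{$\delta$-sheet over $Z$} if there are a map $\mathbf z\colon Y\to Z$ and constants $v_0$, $C$ such that any two points of $Y$ satisfy
\begin{equation}\label{sheet}
|v-v_0|\le\delta,\qquad|E-\tilde E-v_0(\xi-\tilde\xi)|\le\delta|\xi-\tilde\xi|+C|\mathbf z-\tilde{\mathbf z}| .
\end{equation}

\emph{Step 1: covering by sheets.} For each $\delta>0$, a set of type (I) or (III) is covered by countably many sets of type (II) and $\delta$-sheets over sets $Z$ with $\dim_{\rm B}Z\le\eps$.

For type (III), this follows from $E=e+n\om_0((\xi-\lambda)/n)$ and $v=\partial_\xi E$, where $\mathbf z=(\lambda,e)$. An arc of type (I) is locally a sheet over a single point wherever $\xi'\ne0$. The isolated zeros of $\xi'$ are countable. At a non-isolated zero $t_0$, all derivatives of $\xi'$ of order less than $k$ vanish. Since $E'=v\xi'$, we get $|(\xi,E)(t)-(\xi,E)(t_0)|\le C|t-t_0|^k$, uniformly in $t_0$. So the image of these zeros in the $(\xi,E)$-plane has box dimension at most $1/k$.

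The set $\V_\pp$ is also covered by countably many $\delta$-sheets, each over a single point. To see this, note that two eigenvectors satisfy
\[
(\tilde E-E)\la\tilde\psi,\psi\ra=(\tilde\xi-\xi)\la\tilde\psi,V((\xi+\tilde\xi)/2)\psi\ra .
\]
By separability, we can divide the pairs $(\xi,\psi)$ into countably many classes of small diameter, using the graph norm of $\dG(\ka)$ for $\psi$. Each class gives a sheet.

\emph{Step 2: $\V$ is thin.} Suppose that $\V$ is thin up to energy $E_1$. The set $\V_\thr$ is the image of $\V\cap\{|v|<1\}$ under
\[
(\lambda,e,v(\ka))\mapsto(\lambda+\ka,\ e+\om_0(\ka),\ v(\ka)).
\]
This map is analytic and preserves the form $dE-v\,d\xi$. It sends types (II) and (III) into type (III). So $\V_\thr$ is thin up to energy $E_1+m$.

Let $Z_*$ be the set of points with $E\le E_1+m$ over which $\V_\pp\cup\V_\thr$ has at least two velocities. Such a point lies in the base of one of the sets of type (II), or else, for some rational $\delta$, under two $\delta$-sheets whose constants $v_0$ differ by more than $3\delta$. Let these be sheets over $Z_1$ and $Z_2$. Subtracting the two inequalities \eqref{sheet} shows that the points under both sheets form a Lipschitz image of a subset of $Z_1\times Z_2$. Thus $Z_*$ is a countable union of sets of box dimension at most $2\eps$, for every $\eps$.

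Over a point of $\T\setminus Z_*$, the fiber of $\V$ is a single velocity. It belongs to $\V_\thr$ or is covered by Proposition \ref{shells}. So $\V$ is thin up to energy $E_1+m$. By induction it is thin.

\emph{Step 3: the sections.} Put $\tilde\xi=\xi$ in \eqref{sheet}. This shows that $\T(\xi)$ is covered by countably many Lipschitz images of sets of box dimension at most $\eps$. As $\eps$ is arbitrary, $\T(\xi)$ has Hausdorff dimension zero.

Finally, suppose that $\Sigma_\pp\setminus\T_\thr$ lies on countably many analytic graphs. By the argument with two sheets, the velocities in $\V_\pp$ equal the slopes of these graphs except over countably many points. On an analytic arc of type (I), either $\xi'$ has finitely many zeros or $(\xi,E)$ is constant. We can therefore repeat Steps 1--3 with analytic arcs and with one-point sets $Z$. This shows that $\T(\xi)$ is countable.
\end{proof}

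\section{Wave operators and asymptotic completeness}

\begin{proposition}\label{vacua}
The spectrum of $H(\xi)$ on $\cK_\pm(\xi)$ is contained in $\T(\xi)$.
\end{proposition}

\begin{proof}
We treat $\cK_+$. For $\cK_-$ one averages over negative times. Let $E$ be in the spectrum of $H(\xi)$ on $\cK_+(\xi)$. Since this space is invariant under $e^{ib\cdot K}$, there are unit vectors $\Psi_n\in\cK_+(\xi)\cap\Hi_0$ with spectral support in $[E-\frac1n,E+\frac1n]$. They give solutions of type (A) with $u_+=0$. We first fix $n$ and $L\ge8$, and let $T\to\infty$. The constants below do not depend on $n$.

\emph{Step 1: there are no bosons far beyond $\sqrt T$.} Put $R=L\sqrt T$. We claim that
\begin{equation}\label{diffusive}
\limsup_{T\to\infty}\ \sup_{0\le t\le T}\|\one_{|y|\ge R}u(t)\|\le C/L .
\end{equation}
Rescale by $R$ about the time $t$, as in the proof of Proposition \ref{defect}, and apply Lemma \ref{enss} with $O=\{|y|\ge1\}$. The outgoing term vanishes. The incoming term is a rescaling of $\|A_-^*e^{itR^{-2}\Delta}u_-\|$. By the adjoint of \eqref{out}, it is at most $C/L+C\|\one_{|y|\ge R/4}u_-\|$. Hence
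\[
\|\one_{|y|\ge R}\,\zeta(Rq/L)\,\zeta(y/R)u(t)\|\le C/L+o(1).
\]
The complementary part $\varphi(t)=(1-\zeta(Rq/L))\zeta(y/R)u(t)$ satisfies $\|(i\partial_t-h)\varphi\|\le CLR^{-2}$. So $\|\varphi(t)\|\le\|\varphi(0)\|+CLTR^{-2}=o(1)+C/L$. This proves \eqref{diffusive}.

\emph{Step 2: the incoming radiation is negligible.} We claim that
\begin{equation}\label{rad}
\lim_{T\to\infty}\sum_{4^j\le L^2T}\overline{D_j^2}=0 .
\end{equation}
By \eqref{avg}, the sum is at most $CL^2\|u_-\|^2$. So we may replace $u_-$ by a vector which is smooth in $q$ and has compact support in $q\neq0$. For such a vector $\|\la2^{-j}y\ra^{-2}e^{it\Delta}u_-\|\le C\la2^{-j}t\ra^{-2}$. Each term is then $O(2^j/T)$, and \eqref{rad} follows.

\emph{Step 3: conclusion.} Choose $T_n$ so large that \eqref{diffusive} and \eqref{rad} hold for $\Psi_n$ at $T=T_n$, up to an error $1/n$, for all integers $8\le L\le n$. Let $\rho_n$ be the average of $|\Psi_n(t)\ra\la\Psi_n(t)|$ over $[0,T_n]$.

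For $4^j>L^2T_n$ we use \eqref{cont} and \eqref{diffusive}. For the other levels we use Proposition \ref{defect}, \eqref{avg} and \eqref{rad}. With $r=r_0(\delta,1)$ this gives
\[
\lim_{j_0\to\infty}\limsup_n\sum_{j\ge j_0}d_j(\rho_n,r)\le C/L+C_L\delta .
\]
Choose $L$ large and then $\delta$ small. We conclude that $\rho_n$ is slow at $(\xi,E)$. By Proposition \ref{slow}(a), $E\in\T(\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
(a) The operators $a_\pm$ intertwine $H(\xi)$ with $h=-\Delta+h_0$, whose spectrum is purely absolutely continuous. So they annihilate $\Hi_{\rm s}(\xi)$. Together with Proposition \ref{vacua} and Theorem \ref{thm-spec}, this gives
\[
\Hi_{\rm s}(\xi)\subset\cK_\pm(\xi)\subset\Ran\one_{\T(\xi)}(H(\xi))\subset\Hi_{\rm s}(\xi).
\]

(b) We recall the standard construction \cite{HK,DG,FGS}. For $f\in C_0^\infty(\R^3)$, stationary phase gives
\[
\sup_X|\la e^{-it\om}f,e^{-ik\cdot X}G\ra|\le C\la t\ra^{-3/2}.
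\]
By Cook's method and the energy bounds, the operators $e^{itH}a^\#(e^{-it\om}f)e^{-itH}$ and their products converge as $t\to\pm\infty$ on vectors of bounded energy. The limits $a^\#_\pm(f)$ satisfy the canonical commutation relations, and $e^{itH}a_\pm^\#(f)e^{-itH}=a_\pm^\#(e^{it\om}f)$. In particular $a_\pm(f)$ lowers the energy by at least $m$.

In the fiber representation, $a_\pm(f)\Psi$ is obtained by pairing $a_\pm\Psi_\xi$ with $f$. So the space of vectors annihilated by all $a_\pm(f)$ is $\int^\oplus\cK_\pm(\xi)\,d\xi$, which equals $\Hi_{\rm s}$ by (a). The commutation relations then show that $\Omega^\pm$ is isometric on $\Hi_{\rm s}\otimes\F$.

The orthogonal complement of $\Ran\Omega^\pm$ reduces $H$ and is invariant under every $a_\pm(f)$. Suppose that it is non-zero. Then it contains a non-zero vector whose energy is within $m/2$ of the lowest energy in that complement. This vector is annihilated by all $a_\pm(f)$. So it lies in $\Hi_{\rm s}\subset\Ran\Omega^\pm$, a contradiction. Hence $\Omega^\pm$ is unitary.
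\end{proof}

\appendix
\section{Energy and localization bounds}

Let $H_0(\xi)$ be $H(\xi)$ without the interaction. Then $D(|H(\xi)|^n)=D(H_0(\xi)^n)$ for all $n$, with equivalent graph norms, uniformly in $\xi$. For $B=0$ this is proved in \cite[Appendix E]{DM}, and the same induction in half-integer steps applies here. Its only input is that $\phi(G_x)$ maps $D(H_0(\xi)^{s+1/2})$ into $D(H_0(\xi)^s)$. This holds because emission or absorption of a boson shifts $\Pi$, $V$ and $\dG(\om)$ by $O(\la k\ra)$, and $G$ decays rapidly.

By \eqref{tube}, every power of $\Lambda$ is therefore bounded relative to a power of $|H(\xi)|+K^2$. Conversely, every power of $H(\xi)$ is bounded relative to a power of $\Lambda$, locally uniformly in $\xi$. Finally, $H(\xi)$ is quadratic in $\xi$, and $V(\xi)$ is bounded relative to $H_0(\xi)^{1/2}$. By the Helffer--Sj\"ostrand formula, $g(H(\xi))$ thus has bounded $\xi$-derivatives of all orders whenever $g$ is a symbol of negative order. If $g\in C_0^\infty(\R)$, these derivatives map into every $D(H_0(\xi)^n)$.

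\begin{lemma}\label{app}
Let $M\in\mathbb N$. The following bounds hold uniformly for regular solutions, for all $t$, and for $s,R\ge1$.
\begin{enumerate}
\item[(a)] $\|\Lambda^M\Psi(t)\|+\|\la y,z\ra^MJ(t)\|\le C$.
\item[(b)] If $\chi\in C_0^\infty(\R;[0,1])$ equals one on $[\Sigma_0,\sup I_0+2]$, then $\|\la y,z\ra^M(1-\chi(h_0))u(t)\|\le C$.
\item[(c)] For any $\chi\in C_0^\infty(\R)$ there is $c>0$ such that
\[
\|\one_{|z|\ge2s}e^{-ith_0}\chi(h_0)\one_{|z|\le s}\|\le Cs^{-M}\qquad\text{for }|t|\le cs .
\]
Moreover $\|z^ne^{-ith_0}\chi(h_0)\varphi\|\le C_n\|(1+|t|+|z|)^n\varphi\|$ for all $t$.
\item[(d)] In case (B), $\|(\Lambda_1+\om_0)^2\one_{|y|\ge2R}u\|\le C\|\one_{|y|\ge R}u\|+CR^{-M}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first bound follows from the remarks above. The second holds because the Schwartz seminorms of $G_x$ grow polynomially in $x$.

(b) Take $\chi_1\in C_0^\infty(-\infty,\sup I_0+2)$ equal to one on $[\Sigma_0,\sup I_0+1]$. Take $\chi_2\in C_0^\infty(-\infty,\sup I_0+1)$ equal to one near $I_0$. The time frequencies of $u$ lie in $I_0$, so \eqref{ueq} gives
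\[
(1-\chi_1(h))u(t)=\frac1{2\pi}\iint e^{-it'E}\chi_2(E)\,\frac{1-\chi_1(h)}{E-h}\,J(t-t')\,dE\,dt' .
\]
The inner integral is an operator fibered over $(q,\ka)$. All its derivatives in these variables are bounded and decay rapidly in $t'$. By (a),
\begin{equation}\label{ell}
\|\la y,z\ra^M(1-\chi_1(h))u(t)\|\le C .
\end{equation}
Since $h\ge h_0\ge\Sigma_0$, we have $(1-\chi(h_0))\chi_1(h)=0$. Also $\chi(h_0)$ preserves the weights. This proves (b).

(c) We may replace $h_0$ in the exponent by $g(h_0)$, with real $g\in C_0^\infty(\R)$ and $g(e)=e$ on $\operatorname{supp}\chi$. Both $g(h_0)$ and $\chi(h_0)$ are smooth and compactly supported in $\ka$. Differentiation in $\ka$ gives the second bound.

In the variable $z$ both operators are convolutions with rapidly decaying kernels. Truncate the kernels at distance $l=s^{1/2}$. The error is smaller than any power of $s^{-1}$. Conjugation by $e^{|z|/l}$ changes the truncated generator by $O(l^{-1})$ and leaves the truncated cutoff bounded. So the truncated expression has norm at most $Ce^{(C|t|-s)/l}$. This gives the first bound.

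(d) Since $\psi\in\Hi_0$, we have $u=P_0(k)u$, where $P_0(k)$ is the lowest spectral projection of $(K+k_\perp)^2$. The operator $(\Lambda_1+\om_0)^2\chi_1(h)P_0(k)$ is a smooth, compactly supported function of $(q,\ka)$ with values in the bounded operators on $\Hi$. It is therefore a convolution in $y$ with a rapidly decaying kernel. As $\Lambda_1+\om_0$ commutes with functions of $y$, this bounds the contribution of $\chi_1(h)u$. The contribution of $(1-\chi_1(h))u$ is $O(R^{-M})$, by (a), \eqref{ell} and the Cauchy--Schwarz inequality.
\end{proof}

\end{document}
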